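# Online Slack Leverage Thinning for Semidefinite Budgets with Application to Dimension-Free Prophet Inequalities

Claude

*Autonomous unpublished manuscript*

**Abstract.** In many allocation problems each request costs a positive semidefinite matrix, and the total cost must stay below a matrix budget. When requests are random and must be accepted or refused on arrival, the guarantees obtained from matrix concentration deteriorate with the dimension. The Kadison–Singer methods that remove the dimension need the whole input in advance. We propose an online method, *Slack Leverage Thinning* (SLT), whose guarantees do not involve the dimension. Suppose that the expected total cost fits the budget $I$ and that every request has trace at most $\gamma<1$. Then SLT never exceeds the budget and accepts each request with probability at least $(1-\sqrt\gamma)^2$. This constant is optimal for every $\gamma$, even among offline methods. For requests of rank at most $r$ and norm at most $\gamma\le1/2$, we show that the optimal prophet inequality has ratio $\exp\{-\Theta(\sqrt u+u)\}$, where $u=\gamma\log 2r$. We apply the method to the rounding of semidefinite packing programs and to the trimming of dependent data streams.

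## 1. Introduction

A seller with $k$ identical units, facing independent buyers one at a time, can earn a $1-O(1/\sqrt k)$ fraction of what a prophet who sees all buyers in advance would earn (Alaei, 2014). Some resources, however, are consumed in many directions at once. Statistical information, risk and load on a network are quadratic forms, and a cap on such a resource is an inequality between matrices.

**Example (An information budget).** A data holder owns a vector $\theta\in\mathbb R^d$. A client submits a matrix $V$ with $r$ rows and offers a payment for the measurement $V\theta+\varepsilon$, where $\varepsilon$ is standard Gaussian. Answering releases Fisher information $V^TV$, and the holder has promised that the total will never exceed $I$ in any direction. Typically $d$ is very large, while each query has low rank and small norm. Can the holder earn nearly the hindsight optimum however large $d$ is? How small must the queries be?

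The standard approach discards a small random fraction of the requests and applies a matrix Chernoff bound. For requests of norm at most $\gamma$, it loses a fraction of order $\sqrt{\gamma\log(d/\gamma)}$, so it says nothing when $d\to\infty$ with $\gamma$ fixed. For diagonal matrices one can do better, because a request competes only for the coordinates that it touches. A general rank-one request may overlap every eigenvector of the current load, and a single exhausted direction can then block it.

We resolve this difficulty with *Slack Leverage Thinning* (SLT). The method releases the budget gradually and computes the leverage of each request against the unused part. It then accepts the request in a Bernoulli trial whose success probability decreases with that leverage.

*First*, SLT is exactly optimal for contention resolution with rank-one requests, and more generally with requests of trace at most $\gamma$. Each request is accepted with probability at least $(1-\sqrt\gamma)^2$, and seeing all requests in advance does not improve this constant.

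*Second*, for requests of rank $r$, the dimension is replaced by the rank. SLT earns a $1-4\sqrt{\gamma\log 2r}$ fraction of the prophet's value. Matching lower bounds show that the optimal ratio tends to one if and only if $\gamma\log 2r\to0$.

*Third*, SLT stores one $d\times d$ matrix and meets the budget on every sample path. The arrival order may be chosen adaptively from the past.

### Organization

Section 2 discusses earlier work, and Section 3 states the problem. Section 4 describes the method. Section 5 gives the main theorems, first for rank one and then for general rank. Section 6 contains two applications, and Section 7 describes what remains open. The theorems and corollaries are proved in the Appendix.

## 2. Related work

Prophet inequalities are well understood for $k$ units (Hajiaghayi, Kleinberg and Sandholm, 2007; Alaei, 2014) and for matroids (Kleinberg and Weinberg, 2012). Contention resolution was developed by Chekuri, Vondrák and Zenklusen (2014), and its online form by Feldman, Svensson and Zenklusen (2016). Alon et al. (2025) ask which feasibility constraints admit prophet ratios close to one, and show that matroid unions do. Packing linear programs are the diagonal case of our problem. For these, in random order, Kesselheim et al. (2014) obtain a loss governed by column sparsity, matching a lower bound of Agrawal, Wang and Ye (2014).

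For matrix constraints, Harvey and Olver (2014) round fractional solutions using the inequalities of Tropp (2012), with a loss that grows with $d$. Elad, Kale and Naor (2016) study online semidefinite covering. Eghbali, Saunderson and Fazel (2018) study online matrix objectives under a scalar budget. We know of no earlier published dimension-free prophet inequality or online contention resolution scheme for a semidefinite budget.

Offline, the dimension was removed by Marcus, Spielman and Srivastava (2015). Polynomial-time versions are due to Ezeunala and Jiang (2026) and Jadbabaie, Saberi and Sra (2026), among others. Higher-rank signings with a $\sqrt{\log r}$ factor appear in Kathuria (2026) and in *A Simple Walk for Algorithmic Kadison–Singer* (2026). These results control both sides of a partition, which ours do not, but they work with all the matrices at once.

Our analysis uses the barrier method of Batson, Spielman and Srivastava (2012). Inverse-power potentials were used by Allen-Zhu, Liao and Orecchia (2015), and, together with the Lieb–Thirring inequality, by Lee and Sun (2015). The closest online argument is the Online-BSS algorithm of Cohen, Musco and Pachocki (2016), in which matrix barriers follow the stream and the inverse gaps do not increase in expectation. These sparsification methods reweight the selected rows, which is not allowed here. Schatten norms of $A^{1/2}Y^{-1}A^{1/2}$ serve as offline costs in *A Simple Walk*, which credits this device to Song and Yue. Our contribution to the technique is an acceptance probability under which the $q$-th powers of all these norms are supermartingales simultaneously.

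## 3. Overview of the Problem and Preliminaries

For a real positive semidefinite (PSD) matrix $A$, let $\|A\|$ be the operator norm and let $\|A\|_q=(\operatorname{tr}A^q)^{1/q}$. We write $A\preceq B$ if $B-A$ is PSD, and $x_+=\max(x,0)$. Logarithms are natural unless a base is shown.

There are $n$ items with independent data $\omega_1,\dots,\omega_n$. The datum $\omega_i$ determines a $d\times d$ PSD request $A_i$ and an integrable value $W_i\ge0$. A set $S$ is *feasible* if
$$\sum_{i\in S}A_i\preceq I .$$
Any positive definite budget reduces to this one by a change of coordinates.

Items arrive one at a time. On arrival, $i$ and $\omega_i$ are revealed and an irrevocable decision is made. An adversary may choose the next item using all past data and coin tosses, but not the data or coin tosses of items yet to arrive.

In *contention resolution*, we are given deterministic matrices $M_i$ with
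$$\mathrm E A_i\preceq M_i,\qquad \sum_{i=1}^nM_i\preceq I. \tag{1}$$
A scheme is *$c$-selectable* if its accepted set is always feasible and $\mathrm P(i\text{ accepted}\mid\omega_i)\ge c$ almost surely for every $i$. The usual model is the special case $A_i=\xi_ia_i$, with $a_i$ fixed, $\xi_i$ Bernoulli with mean $x_i$, and $\sum_ix_ia_i\preceq I$.

In the *prophet problem*, the laws of the $\omega_i$ are known. A rule has *ratio* $\rho$ if its accepted set is always feasible and has expected value at least $\rho\cdot\mathrm{OPT}$, where
$$\mathrm{OPT}=\mathrm E\max_{S\text{ feasible}}\sum_{i\in S}W_i .$$

A $c$-selectable online scheme gives ratio $c$ by the following standard reduction (see Feldman, Svensson and Zenklusen, 2016). Let $S^*$ be the optimal set, with ties broken in a fixed way, and put $y_i=\mathrm P(i\in S^*\mid\omega_i)$. Draw $\xi_i$ Bernoulli with mean $y_i$ and append it to $\omega_i$. The requests $\xi_iA_i$ are independent. Their means $M_i=\mathrm E[1_{\{i\in S^*\}}A_i]$ satisfy (1), and they obey the same bounds on trace, norm and rank as the $A_i$. Run the scheme on these requests and keep the accepted items with $\xi_i=1$. The expected value is at least $c\sum_i\mathrm E[y_iW_i]=c\cdot\mathrm{OPT}$.

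### 3.1. Slack leverage scores

For a positive definite matrix $Y$, representing unused budget, the *slack leverage* of a request $A$ is
$$h(A,Y)=\|Y^{-1/2}AY^{-1/2}\|=\|A^{1/2}Y^{-1}A^{1/2}\| .$$
For $A=vv^T$ it equals $v^TY^{-1}v$. The matrix $Y-A$ is positive definite exactly when $h(A,Y)<1$.

## 4. Slack Leverage Thinning Method

SLT starts with a reserve $\delta I$. Whenever an item arrives, a multiple of its mean bound $M_i$ is added to the slack, whatever the realized request turns out to be.

> **Algorithm 1: Slack Leverage Thinning**
>
> **Parameters:** reserve $\delta>0$, release rate $b\in(0,1]$, integer power $q\ge1$.
>
> **Initialization:** $X_0=\delta I$.
>
> At step $t=1,\dots,n$, when item $i$ arrives:
>
> 1. **Release.** Set $Y_t=X_{t-1}+bM_i$.
> 2. **Bernoulli trial.** Draw an independent uniform $U_i\in(0,1)$. Accept the item if $U_i<b\,(1-h(A_i,Y_t))_+^q$.
> 3. **Update.** Set $X_t=Y_t-A_i$ if the item is accepted, and $X_t=Y_t$ otherwise.

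An accepted item has leverage below one, so every $X_t$ is positive definite. Hence, at every step and on every sample path,
$$\sum_{i\text{ accepted}}A_i\ \preceq\ \delta I+b\sum_{i\text{ arrived}}M_i. \tag{2}$$
Under (1), the accepted set is feasible when $b=1-\delta$.

The algorithm needs $M_i$ only when item $i$ arrives. Each step requires one generalized eigenvalue computation. If $A_i$ and $M_i$ have rank one, the Sherman–Morrison formula reduces the cost to $O(d^2)$ operations.

### 4.1. Hyperparameter specification

**Reserve and release rate.** For packing we take $b=1-\delta$. A larger reserve lowers the leverage scores but also lowers $b$. For requests of trace at most $\gamma$, the two effects balance at $\delta=\sqrt\gamma$.

**Power.** A larger $q$ refuses requests sooner, but measures their size in a smaller Schatten norm. We take $q=1$ under a trace bound. For rank $r$ and norm $\gamma$, with $u=\gamma\log2r\le1/16$, we take $q=\max(1,\lceil\log r\rceil)$ and $\delta=2\sqrt u$. For larger $u$ we take $q=\lceil5\log2r\rceil$ and $\delta=3/4$.

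## 5. Theoretical Results

### 5.1. Thinning of rank-one streams

A rank-one request has trace equal to its norm, and the guarantee below needs only the trace bound.

**Theorem 5.1.** *Let $0<\gamma<1$.*

*(i) If (1) holds and $\operatorname{tr}A_i\le\gamma$ almost surely for every $i$, then SLT with $q=1$, $\delta=\sqrt\gamma$ and $b=1-\sqrt\gamma$ is $(1-\sqrt\gamma)^2$-selectable. In particular, the prophet problem for requests of trace at most $\gamma$ admits ratio $(1-\sqrt\gamma)^2$ in every dimension.*

*(ii) For every $\eta>0$ there are $d$, $n$, $x\in(0,1]$ and vectors $v_1,\dots,v_n\in\mathbb R^d$, with $|v_i|^2\le\gamma$ and $x\sum_iv_iv_i^T\preceq I$, such that*
$$\sum_{i\in S}v_iv_i^T\preceq I\quad\Longrightarrow\quad |S|\le\{(1-\sqrt\gamma)^2+\eta\}\,nx .$$
*Consequently no scheme, online or offline, has selectability above $(1-\sqrt\gamma)^2$ on all rank-one instances of norm at most $\gamma$.*

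*Remark 5.1.* Suppose that $\sum_iv_iv_i^T=I$ and $|v_i|^2\le\gamma$. Marcus, Spielman and Srivastava (2015, Corollary 1.5) partition the vectors into $k$ parts whose sums have norm at most $(1/\sqrt k+\sqrt\gamma)^2$. A uniformly chosen part contains each vector with probability $1/k$.

SLT produces a random set with the same guarantee in one pass. For $\lambda>0$ with $\sqrt\lambda+\sqrt\gamma\le1$, take $A_i=M_i=v_iv_i^T$, $q=1$, and
$$\delta=\sqrt\gamma(\sqrt\lambda+\sqrt\gamma),\qquad b=\sqrt\lambda(\sqrt\lambda+\sqrt\gamma).$$
By (2), the accepted sum has norm at most $(\sqrt\lambda+\sqrt\gamma)^2$. By Theorem 5.2 below, each vector is accepted with probability at least $b(1-\gamma/\delta)=\lambda$.

### 5.2. Thinning of rank-$r$ streams

In general, the guarantee for an item depends only on its own size. The other requests need not be bounded.

**Theorem 5.2.** *Suppose that $\mathrm EA_i\preceq M_i$ for every $i$. For all $\delta>0$, $b\in(0,1]$ and integers $q\ge1$, SLT satisfies (2) and*
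$$\mathrm P(i\text{ accepted}\mid\omega_i)\ \ge\ b\Big(1-\frac{\|A_i\|_q}{\delta}\Big)_+^q\quad\text{almost surely}. \tag{3}$$

Now consider all instances, of any dimension and length, with $\|A_i\|\le\gamma$ and $\operatorname{rank}A_i\le r$. Let $c(\gamma,r)$ be the best online selectability, and $\rho(\gamma,r)$ the best prophet ratio, that can be guaranteed on this class.

**Theorem 5.3.** *Let $0<\gamma\le1/2$, let $r\ge1$ be an integer, and put $u=\gamma\log2r$. Then $c(\gamma,r)\ge(1-2\sqrt u)_+^2$, and*
$$e^{-28(\sqrt u+u)}\ \le\ c(\gamma,r)\ \le\ \rho(\gamma,r)\ \le\ e^{-(\sqrt u+u)/750}.$$
*SLT attains the lower bounds. The upper bound holds already for diagonal requests arriving in a fixed, known order.*

Thus, up to the constants in the exponent, a semidefinite budget is no harder than a system of scalar budgets in which each item uses at most $r$ resources.

## 6. Applications

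### 6.1. Rounding of semidefinite packing programs

Let $a_1,\dots,a_n$ be PSD matrices, and let $x\in[0,1]^n$ satisfy $\sum_ix_ia_i\preceq I$. The pairs $(a_i,x_i)$ are fixed in advance but may be revealed one at a time, in the order $1,\dots,n$. Let $R$ contain each $i$ independently with probability $x_i$. Run SLT with $b=1-\delta$, $A_i=1_{\{i\in R\}}a_i$ and $M_i=x_ia_i$, and let $S$ be the set of accepted elements of $R$.

Other constraints can be imposed at the same time. Following Chekuri, Vondrák and Zenklusen (2014), call a randomized map $\pi$ with $\pi(T)\subseteq T$ a *monotone $c'$-balanced scheme* if, for every $i$:

- $\mathrm P(i\in\pi(T))$ is nonincreasing over sets $T\ni i$;
- $\mathrm P(i\in\pi(R))\ge c'x_i$.

**Corollary 6.1.** *Put $c=\min_i(1-\delta)(1-\|a_i\|_q/\delta)_+^q$. Let $f$ be monotone and submodular with $f(\emptyset)=0$. Then $S$ is feasible and $\mathrm Ef(S)\ge c\,\mathrm Ef(R)$. More generally, if $\pi$ is a monotone $c'$-balanced scheme run with independent coins, then*
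$$\mathrm Ef(S\cap\pi(R))\ge cc'\,\mathrm Ef(R).$$

Take $f$ linear and combine this with Theorem 5.1(ii). Over all semidefinite packing programs with $\operatorname{tr}a_i\le\gamma$, the infimum of the ratio of the integer optimum to the fractional optimum is exactly $(1-\sqrt\gamma)^2$. One pass over the fractional solution attains this ratio in expectation.

### 6.2. Trimming of a dependent data stream

Sample second-moment matrices can be far too large when only two moments exist. SLT corrects this online by discarding a number of observations that does not grow with $n$.

**Corollary 6.2.** *Let $z_1,\dots,z_n$ be random vectors in $\mathbb R^d$ with $\mathrm E[z_tz_t^T\mid z_1,\dots,z_{t-1}]\preceq\Sigma$ for a known positive definite $\Sigma$. For every $\varepsilon>0$, SLT discards at most $d/\varepsilon$ observations in expectation, and the retained ones always satisfy*
$$\frac1n\sum_{t\text{ retained}}z_tz_t^T\preceq(1+\varepsilon)\Sigma .$$

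## 7. Summary

We have presented an online selection method for a semidefinite budget whose guarantees are free of the dimension. It has the optimal selectability under a trace bound. For every rank, its prophet ratio is optimal up to constants in the exponent.

### Scope of applicability

The guarantee (3) requires independent items and known upper bounds on their means. It does not cover an adversary who sees future requests before choosing the order. The exact constant in Theorem 5.1 is relative to the relaxation (1). Against the integer hindsight optimum, we determine the order of the loss but not its constant.

### Future work

It remains open whether a ratio of $1-O(\sqrt{\gamma\log2r})$ is possible when an unknown set of items arrives in random order. A second question is the sharp leading constant in Theorem 5.3 for $r\ge2$.

## Appendix: Proofs

### A.1. Standard facts

**(F1)** For PSD matrices $C,H$ and an integer $q\ge1$, $\operatorname{tr}[(C^{1/2}HC^{1/2})^q]\le\operatorname{tr}(C^qH^q)$ (Lieb and Thirring, 1976). The map $P\mapsto\operatorname{tr}P^q$ is nondecreasing and convex on the PSD cone (Bhatia, 1997).

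**(F2)** Ordered singular values satisfy $\sum_j(\sigma_j(H)-\sigma_j(H'))^2\le\|H-H'\|_F^2$ (Mirsky's inequality; see Bhatia, 1997).

**(F3)** A $\Lambda$-Lipschitz function of a standard Gaussian vector exceeds its mean by $t$ or more with probability at most $e^{-t^2/(2\Lambda^2)}$. A $d\times n$ standard Gaussian matrix has expected operator norm at most $\sqrt d+\sqrt n$ (Davidson and Szarek, 2001).

**(F4)** Let $H$ be a $d\times m$ standard Gaussian matrix with $m/d\to\alpha\in(0,\infty)$. The empirical eigenvalue distribution of $HH^T/d$ converges weakly, in probability, to a deterministic law whose support has right endpoint $(1+\sqrt\alpha)^2$ (Marchenko and Pastur, 1967).

**(F5)** If $D$ is Binomial$(m,1/2)$, then $\mathrm E|D-s|\ge\mathrm E|D-m/2|\ge\sqrt{m/8}$ for all real $s$. The first inequality follows from symmetry and convexity. The second is Khinchin's inequality with the constant of Szarek (1976).

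### A.2. A family of supermartingales

Fix an integer $q\ge1$ and a PSD matrix $K$. For positive definite $Y$, define
$$\Phi_K(Y)=\operatorname{tr}\big[(KY^{-1}K)^q\big],\qquad G_K(Y)=Y^{-1/2}\big(Y^{-1/2}K^2Y^{-1/2}\big)^qY^{-1/2}.$$
The matrix $G_K(Y)$ is PSD.

**Lemma A.1.** *Let $Y$ be positive definite, and let $A$ be PSD with $h=h(A,Y)<1$. Then*
$$q\operatorname{tr}(G_K(Y)A)\ \le\ \Phi_K(Y-A)-\Phi_K(Y)\ \le\ \frac{q\operatorname{tr}(G_K(Y)A)}{(1-h)^q}.$$

*Proof.* Put $C=Y^{-1/2}K^2Y^{-1/2}$, $Z=Y^{-1/2}AY^{-1/2}$ and $H=(I-Z)^{-1}$. The eigenvalues of $Z$ lie in $[0,h]$, and $(Y-A)^{-1}=Y^{-1/2}HY^{-1/2}$. By cyclicity of the trace,
$$\Phi_K(Y)=\operatorname{tr}C^q,\qquad \Phi_K(Y-A)=\operatorname{tr}\big[(C^{1/2}HC^{1/2})^q\big],\qquad \operatorname{tr}(G_K(Y)A)=\operatorname{tr}(C^qZ).$$

Since $H\succeq I+Z$, the monotonicity and convexity in (F1) give
$$\Phi_K(Y-A)\ge\operatorname{tr}\big[(C+C^{1/2}ZC^{1/2})^q\big]\ge\operatorname{tr}C^q+q\operatorname{tr}(C^qZ).$$
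This is the lower bound.

For $0\le z\le h$,
$$(1-z)^{-q}-1=\frac{1-(1-z)^q}{(1-z)^q}\le\frac{qz}{(1-h)^q}.$$
Hence $H^q\preceq I+q(1-h)^{-q}Z$. By the Lieb–Thirring inequality,
$$\Phi_K(Y-A)\le\operatorname{tr}(C^qH^q)\le\operatorname{tr}C^q+q(1-h)^{-q}\operatorname{tr}(C^qZ).\qquad\square$$

In the next lemma, $A_{(t)}$, $M_{(t)}$ and $U_{(t)}$ denote the request, mean bound and uniform variable used at step $t$. The requests need not be independent.

**Lemma A.2.** *Let $(\mathcal F_t)$ be a filtration such that, for each $t$:*

- *$A_{(t)}$ and $U_{(t)}$ are $\mathcal F_t$-measurable, and $M_{(t)}$ is $\mathcal F_{t-1}$-measurable;*
- *$\mathrm E[A_{(t)}\mid\mathcal F_{t-1}]\preceq M_{(t)}$;*
- *$U_{(t)}$ is uniform given $\mathcal F_{t-1}$ and $A_{(t)}$.*

*Then, for every deterministic PSD matrix $K$, the process $\Phi_K(X_t)$ is a nonnegative supermartingale starting at $\delta^{-q}\operatorname{tr}K^{2q}$. Moreover, $\Phi_K(Y_t)\le\Phi_K(X_{t-1})$.*

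*Proof.* Write $G=G_K(Y_t)$, which is $\mathcal F_{t-1}$-measurable. Since $X_{t-1}=Y_t-bM_{(t)}$ is positive definite, the lower bound in Lemma A.1 gives
$$\Phi_K(Y_t)+bq\operatorname{tr}(GM_{(t)})\le\Phi_K(X_{t-1}). \tag{4}$$
This proves the last assertion.

Let $h=h(A_{(t)},Y_t)$. If $h<1$, the request is accepted with probability $b(1-h)^q$, so the upper bound in Lemma A.1 gives
$$\mathrm E[\Phi_K(X_t)\mid\mathcal F_{t-1},A_{(t)}]\le\Phi_K(Y_t)+bq\operatorname{tr}(GA_{(t)}).$$
If $h\ge1$, then $X_t=Y_t$ and the same inequality holds. Now average over $A_{(t)}$. Since $G$ is PSD, the right side averages to at most the left side of (4). Therefore $\mathrm E[\Phi_K(X_t)\mid\mathcal F_{t-1}]\le\Phi_K(X_{t-1})$. $\square$

**Lemma A.3.** *Let $a$ be a fixed PSD matrix and put $K=a^{1/2}$. If a random positive definite matrix $Y$ satisfies $\mathrm E\Phi_K(Y)\le\delta^{-q}\operatorname{tr}a^q$, then*
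$$\mathrm E\,(1-h(a,Y))_+^q\ge(1-\|a\|_q/\delta)_+^q .$$

*Proof.* We have $h(a,Y)^q=\|KY^{-1}K\|^q\le\Phi_K(Y)$. Thus $\mathrm Eh(a,Y)\le(\mathrm E\Phi_K(Y))^{1/q}\le\|a\|_q/\delta$. The function $h\mapsto(1-h)_+^q$ is convex and nonincreasing, so Jensen's inequality gives the claim. $\square$

### A.3. Proof of Theorem 5.2

Inequality (2) was shown in Section 4. Let $\mathcal F_t$ be generated by the adversary's private randomness and by the indices, data and uniform variables of the first $t$ arrivals. The index presented at step $t$ is $\mathcal F_{t-1}$-measurable. On the event that it equals $j$, the pair $(\omega_j,U_j)$ has not yet been read, so its conditional law given $\mathcal F_{t-1}$ is its original law. Lemma A.2 therefore applies.

Fix $i$, and let $\tau$ be the step at which it arrives. Then $\tau-1$ is a bounded stopping time. For any fixed PSD matrix $a$, optional stopping with $K=a^{1/2}$ gives
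$$\mathrm E\Phi_K(Y_\tau)\le\mathrm E\Phi_K(X_{\tau-1})\le\delta^{-q}\operatorname{tr}a^q .$$

The matrix $Y_\tau=X_{\tau-1}+bM_i$ is a function of the adversary's randomness and the pairs $(\omega_j,U_j)$ with $j\ne i$. It is therefore independent of $(\omega_i,U_i)$, and
$$\mathrm P(i\text{ accepted}\mid\omega_i)=b\,\Big[\mathrm E\,(1-h(a,Y_\tau))_+^q\Big]_{a=A_i}.$$
Lemma A.3 yields (3). $\square$

### A.4. Proof of Theorem 5.1

**Part (i).** By (2), the accepted set is feasible. By (3), each item is accepted with conditional probability at least $(1-\sqrt\gamma)(1-\gamma/\sqrt\gamma)=(1-\sqrt\gamma)^2$. The prophet inequality follows from the reduction in Section 3.

**Part (ii).** Fix $\varepsilon>0$ and put
$$s=(1+\varepsilon)/\sqrt\gamma,\qquad \alpha=(s-1)^2+\varepsilon,$$
so that $1+\sqrt\alpha>s$. Fix an integer $L\ge\max(1/\gamma,\alpha+1)$. Let $n=Ld$ and $m=\lceil\alpha d\rceil\le n$. Let $\Gamma$ be a $d\times n$ standard Gaussian matrix with columns $g_i$, and set
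$$v_i=\frac{g_i}{s\sqrt d},\qquad x=\frac1{\gamma(1+\sqrt L)^2}\le1 .$$

By (F3), with probability tending to one as $d\to\infty$,
$$\max_i|g_i|\le(1+\varepsilon)\sqrt d,\qquad \|\Gamma\|\le(1+\varepsilon)(1+\sqrt L)\sqrt d .$$
On this event, $|v_i|^2\le\gamma$ for all $i$ and $x\sum_iv_iv_i^T\preceq I$.

Let $\Gamma_S$ be the submatrix with columns in $S$. Then $\sum_{i\in S}v_iv_i^T\preceq I$ exactly when $\|\Gamma_S\|\le s\sqrt d$. For a $d\times m$ matrix $H$, let $\sigma_1(H)^2\ge\dots\ge\sigma_d(H)^2$ be the eigenvalues of $HH^T$, and define
$$F(H)=\frac1d\sum_{j=1}^d\min\Big\{1,\Big(\frac{\sigma_j(H)}{\sqrt d}-s\Big)_+\Big\}.$$
By (F2) and the Cauchy–Schwarz inequality, $F$ is $(1/d)$-Lipschitz in the Frobenius norm. By (F4) and $1+\sqrt\alpha>s$, the mean $\mathrm EF(\Gamma_S)$ for $|S|=m$ converges to some $\kappa>0$.

A feasible set of size $m$ has $F(\Gamma_S)=0$. For large $d$, (F3) applied to $-F$ and a union bound give
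$$\mathrm P(\text{some set of size }m\text{ is feasible})\le2^{Ld}e^{-\kappa^2d^2/8}\longrightarrow0 .$$
Subsets of feasible sets are feasible. Hence some realization satisfies the required bounds on the $v_i$ and has no feasible set larger than $\alpha d$. Finally,
$$\frac{\alpha d}{nx}=\alpha\gamma\,\frac{(1+\sqrt L)^2}{L},$$
which is at most $(1-\sqrt\gamma)^2+\eta$ for $\varepsilon$ small and then $L$ large.

For the last assertion, let $A_i=\xi_iv_iv_i^T$, where the $\xi_i$ are independent Bernoulli variables with mean $x$. A $c$-selectable scheme accepts at least $cnx$ items with $\xi_i=1$ in expectation, and these items satisfy $\sum v_iv_i^T\preceq I$. Thus $c\le(1-\sqrt\gamma)^2+\eta$. $\square$

### A.5. Proof of Theorem 5.3

The inequality $c(\gamma,r)\le\rho(\gamma,r)$ is the reduction in Section 3.

**Lower bounds.** We use (3) with $b=1-\delta$ and $\|A_i\|_q\le\gamma r^{1/q}$.

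Let $q=\max(1,\lceil\log r\rceil)$. Then $r^{1/q}\le e$ and $q\le1+\log r\le(\log2r)/\log2$, so $q\|A_i\|_q\le4u$. If $u<1/4$, take $\delta=2\sqrt u$. Bernoulli's inequality gives
$$c(\gamma,r)\ge(1-\delta)(1-4u/\delta)=(1-2\sqrt u)^2 .$$
For $u\le1/16$, this is at least $e^{-8\sqrt u}$.

For $u>1/16$, take $\delta=3/4$ and $q=\lceil5\log2r\rceil\le7\log2r$. Then $\|A_i\|_q/\delta\le\frac43e^{1/5}\gamma\le\frac53\gamma$. Also $1-\frac53\gamma\ge e^{-4\gamma}$ on $[0,1/2]$, by convexity and the values at the endpoints. Hence
$$c(\gamma,r)\ge\tfrac14e^{-28u}\ge e^{-8\sqrt u-28u}.$$

**Upper bound.** Let $k=\lfloor1/\gamma\rfloor\ge2$, and call the coordinates *bins*. Each request below is diagonal, with entry $\gamma$ on the bins that the item uses and zero elsewhere. A set is feasible exactly when no bin is used more than $k$ times. The three instances adapt constructions of Hajiaghayi, Kleinberg and Sandholm (2007), Agrawal, Wang and Ye (2014), and Kleinberg and Weinberg (2012), respectively.

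*Instance 1.* There is one bin. First come $k$ items of value 1. Then come $k$ items with independent values, equal to 0 or 2 with equal probability. Let $D$ count the items of value 2. The prophet earns $k+D$, so $\mathrm{OPT}=3k/2$.

An online rule leaves $s$ places after the first phase, with $s$ independent of $D$. It earns at most
$$k-s+2\min(s,D)=k+D-|D-s| .$$
By (F5), it loses at least $\sqrt{k/8}$ in expectation. Hence $\rho(\gamma,r)\le1-1/(5\sqrt k)$.

*Instance 2.* Let $\ell$ be an integer with $16\le\ell\le k$ and $2^{\ell-1}\le r$. The bins are the points of $\{0,1\}^\ell$. An item of type $(j,e)$ uses the bins whose $j$-th coordinate is $e$. A set with $n_j$ items of type $(j,0)$ and $n_j'$ of type $(j,1)$ is feasible exactly when $\sum_j\max(n_j,n_j')\le k$.

Write $k=m_1+\dots+m_\ell$ with integers $m_j\ge\lfloor k/\ell\rfloor\ge k/(2\ell)$. First come $k$ items of each type $(j,0)$, all of value 1. Then come $2m_j$ items of each type $(j,1)$, with independent values, equal to 0 or 1 with equal probability. Let $D_j$ count the items of type $(j,1)$ with value 1, and put $D=\sum_jD_j$.

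The prophet chooses $n_j'\le D_j$ summing to $\min(k,D)$, and $n_j\ge n_j'$ summing to $k$. No feasible set earns more. Since $\mathrm ED=k$ and $\operatorname{Var}D=k/2$,
$$2k\ \ge\ \mathrm{OPT}=2k-\tfrac12\mathrm E|D-k|\ \ge\ 2k-\sqrt{k/8}.$$

An online rule chooses the $n_j$ independently of the $D_j$, with $\sum_jn_j\le k$. Ignoring accepted items of value zero, it earns
$$\sum_j(n_j+n_j')\le k+\sum_j\min(n_j,D_j)=k+\tfrac12\sum_j\big(n_j+D_j-|D_j-n_j|\big).$$
By (F5), the expectation is at most $2k-\frac14\sum_j\sqrt{m_j}\le2k-\sqrt{k\ell/32}$. As $\ell\ge16$, the loss is at least $\sqrt{k\ell/128}$. Dividing by $\mathrm{OPT}\le2k$ gives
$$\rho(\gamma,r)\le1-\tfrac1{23}\sqrt{\ell/k}.$$

Instance 1 gives the same inequality for $1\le\ell<16$. Take $\ell=\min(k,\lfloor\log_22r\rfloor)$, so that $\ell/k\ge\min(1,u/2)$. We obtain
$$\rho(\gamma,r)\le\exp\{-\min(1,\sqrt u)/33\}. \tag{5}$$

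*Instance 3.* Suppose that $p=\lfloor r^{1/(4k)}\rfloor\ge2$. Put $T=p^{4k}\le r$ and $N=kp^p$. There are $N$ groups, and group $g$ consists of the items $(g,y)$ with $y\in\mathbb Z_p$. For maps $s_1,\dots,s_T$ from the groups to $\mathbb Z_p$, let item $(g,y)$ use the $T$ bins $(t,\,y+s_t(g))$.

Choose all the $s_t(g)$ independently and uniformly. Any $k+1$ items from distinct groups fail to have a common bin with probability $(1-p^{-k})^T\le\exp(-p^{3k})$. There are at most $(Np)^{k+1}$ such sets of items, and
$$(k+1)\log(Np)<p^k(k+p^2)\le p^{3k}.$$
We may therefore fix maps for which any $k+1$ items from distinct groups have a common bin. Each bin is used by exactly one item of each group. Hence a set is feasible exactly when it meets at most $k$ groups.

The items arrive group by group, with independent values equal to 1 with probability $1/p$ and 0 otherwise. Divide the groups into $k$ batches of size $p^p$. With probability at least $1-1/e$, a given batch contains a group whose values are all 1. Thus $\mathrm{OPT}\ge(1-1/e)kp$.

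When an online rule first accepts an item of value 1 from a group, the remaining items of that group have conditional expected total value below 1. This happens for at most $k$ groups, so the rule earns at most $2k$ in expectation. Therefore
$$\rho(\gamma,r)\le4/p\le8r^{-1/(4k)}\le8r^{-\gamma/4}\le9e^{-u/4}. \tag{6}$$
If $p=1$, then (6) holds trivially.

For $u\le18$, we have $\sqrt u+u\le22.5\min(1,\sqrt u)$, and (5) gives the stated upper bound. For $u>18$, (6) gives $\rho(\gamma,r)\le e^{-u/8}\le e^{-(\sqrt u+u)/16}$. $\square$

### A.6. Proof of Corollary 6.1

Feasibility follows from (2). The first inequality is the case $\pi(T)=T$ of the second.

Let $\xi_j=1_{\{j\in R\}}$, $R_{<i}=R\cap\{1,\dots,i-1\}$ and $\Delta_i=f(R_{<i}\cup\{i\})-f(R_{<i})$. Then $\mathrm Ef(R)=\sum_ix_i\mathrm E\Delta_i$. By submodularity,
$$f(S\cap\pi(R))\ge\sum_i1_{\{i\in S\cap\pi(R)\}}\,\Delta_i. \tag{7}$$

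Fix $i$ with $x_i>0$, and put
$$\psi=\Delta_i\cdot\mathrm P\big(i\in\pi(R\cup\{i\})\mid R\big).$$
Both factors are nonnegative, nonincreasing functions of $(\xi_j)_{j\ne i}$. Such functions of independent variables are nonnegatively correlated (Harris, 1960), so $\mathrm E\psi\ge c'\mathrm E\Delta_i$. The $i$-th term of (7) has expectation
$$x_i\,\mathrm E\big[\psi\cdot b(1-h(a_i,Y_i))_+^q\big]. \tag{8}$$
It suffices to show that (8) is at least $c\,x_i\mathrm E\psi$. We may assume that $\mathrm E\psi>0$.

Let $\mathrm Q$ be the probability measure with density $\psi/\mathrm E\psi$. Under $\mathrm Q$, the $U_j$ remain independent uniforms, independent of the $\xi_j$. For $j<i$ and $e\in\{0,1\}$, let $\psi_e$ be the $\mathrm P$-average of $\psi$ over the coordinates after $j$, with $\xi_1,\dots,\xi_{j-1}$ held fixed and $\xi_j=e$. Then $\psi_1\le\psi_0$, so, $\mathrm Q$-almost surely,
$$\mathrm Q(\xi_j=1\mid\xi_1,\dots,\xi_{j-1})=\frac{x_j\psi_1}{x_j\psi_1+(1-x_j)\psi_0}\le x_j .$$

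Lemma A.2 therefore applies under $\mathrm Q$ to the first $i-1$ steps. Together with the pathwise inequality (4), it gives $\mathrm E_{\mathrm Q}\Phi_K(Y_i)\le\delta^{-q}\operatorname{tr}a_i^q$ for $K=a_i^{1/2}$. By Lemma A.3 under $\mathrm Q$, (8) is at least $c\,x_i\mathrm E\psi$. Summing over $i$ completes the proof. $\square$

### A.7. Proof of Corollary 6.2

Run SLT with $q=b=1$, $\delta=\varepsilon$, $M_t=I/n$ and $A_t=\Sigma^{-1/2}z_tz_t^T\Sigma^{-1/2}/n$. The matrix bound is (2). Lemma A.2 applies to the filtration generated by the $z_t$ and $U_t$. With $K=I$, it gives
$$\mathrm P(z_t\text{ discarded})\le\mathrm Eh(A_t,Y_t)=\mathrm E\operatorname{tr}(Y_t^{-1}A_t)\le\frac1n\mathrm E\operatorname{tr}Y_t^{-1}\le\frac d{\varepsilon n}.$$
Summing over $t$ proves the claim. $\square$
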